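\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Second derivatives for the $p$-Laplacian in $\R^3$]
{$W^{2,2}$ regularity for $p$-harmonic functions and the normalized
$p$-Poisson problem in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
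We prove that $p$-harmonic functions in $\R^3$ belong to
$W^{2,2}_{\loc}$ for every $1<p<\infty$. The classical range is $p<5$.
In fact $|D^2u|^2/|Du|$ is locally integrable, and $D^2u\in L^q_{\loc}$
for some $q>2$. We also obtain a $W^{2,q}_{\loc}$ estimate with $q>2$
for viscosity solutions of
$$-\Delta_p^Nu=f\qquad\text{in}\quad\Om\subset\R^3,$$
for all $1<p<\infty$ and $f\in C\cap L^3$. Both proofs study the
deviations of a solution from planes, uniformly in the slope. In the
first we apply the Gauss--Bonnet theorem to their level surfaces, and in
the second we use compactness and iteration.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the second derivatives of solutions to
\begin{equation}\label{eq:main}
-\Delta_p^Nu=f\qquad\text{in}\quad\Om\subset\R^3,
\end{equation}
where $1<p<\infty$ and
\[
\Delta_p^Nu:=\Delta u+(p-2)\Delta_\infty^Nu,\qquad
\Delta_\infty^Nu:=|Du|^{-2}\langle D^2u\,Du,Du\rangle .
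\]
For $f=0$ the solutions are the $p$-harmonic functions, that is, the weak
solutions of $\diver(|Du|^{p-2}Du)=0$. They are of class $C^{1,\alpha}$,
and smooth outside their critical set. It is an old question whether they
have square integrable second derivatives across that set. In the plane
they do, for every $p$, see \cite{IM}. In $\R^n$, $n\ge3$, Manfredi and
Weitsman \cite{MW} proved this in 1988 for $1<p<3+\frac2{n-2}$, which is
the range of the Cordes condition. To our knowledge, for large $p$ not even
$W^{2,1}_{\loc}$ regularity was known in any dimension $n\geq 3$.

We settle the question in dimension three.

\begin{theorem}\label{thm:1}
Let $1<p<\infty$ and let $u$ be $p$-harmonic in $\Om\subset\R^3$. Then
$u\in W^{2,2}_{\loc}(\Om)$, and for every ball $B_{2r}\subset\subset\Om$,
\begin{equation}\label{eq:weighted}
\int_{B_r}\frac{|D^2u|^2}{|Du|}\,dx\le\frac{C(p)}{r^2}\int_{B_{2r}}|Du|\,dx .
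\end{equation}
Moreover, $|Du|^\beta Du\in W^{1,2}_{\loc}(\Om)$ for every $\beta\ge-\frac12$.
\end{theorem}

The integrand is understood to be zero on $\{Du=0\}$, where $D^2u=0$ almost
everywhere. Earlier weighted estimates require an exponent $\beta$ that
grows with $p$. Bojarski and Iwaniec \cite{BI} treated $\beta=(p-2)/2$. Dong,
Peng, Zhang and Zhou \cite{DPZZ} and Sarsa \cite{Sarsa} reached
\[
\beta>\frac12\Big(p-3-\frac{p-1}{n-1}\Big),
\]
which for $n=3$ reads $\beta>(p-5)/4$. Very recently Kim \cite{Kim} extended
this range to the endpoint and to an interval below it. The exponent
$-\frac12$ in Theorem \ref{thm:1} does not depend on $p$.

The threshold of \cite{DPZZ,Sarsa} comes from a pointwise inequality whose
worst case is a function with round level surfaces. The maximum principle
forbids closed level surfaces, and in $\R^3$ the Gauss--Bonnet theorem
converts this fact into an integral inequality that is quadratic in $D^2u$.
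We apply the inequality to all the functions $u(x)-\ell\cdot x$ and average
over the slope $\ell$.

Together with the H\"older continuity of the gradient, the weight in
\eqref{eq:weighted} yields integrability above $2$. Throughout the paper
$\alpha\in(0,1)$ is any exponent for which the a priori estimate
\eqref{eq:holder} for $p$-harmonic functions holds, and
\[
q_0:=2+\frac{\alpha}{1-\alpha}>2 .
\]

\begin{theorem}\label{thm:2}
Let $1<p<\infty$ and let $u$ be a bounded $p$-harmonic function in
$\Om\subset\R^3$. Then for every $\Om'\subset\subset\Om$,
\[
\|D^2u\|_{L^{q_0}(\Om')}\le C(p,\alpha,\Om',\Om)\,\|u\|_{L^\infty(\Om)} .
\]
\end{theorem}

For the inhomogeneous equation, Attouchi, Parviainen and Ruosteenoja
\cite{APR} proved $C^{1,\alpha}$ regularity for all $p>1$ and bounded
continuous $f$. The $W^{2,2}$ estimates we know of in dimensions $n\ge3$ rest
on Cordes type conditions and so restrict $p$, see \cite{AR}. The next theorem
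has no such restriction.

\begin{theorem}\label{thm:3}
Let $1<p<\infty$, $3\le m<\infty$, $2\le q<\min(m,q_0)$, and
$f\in C(\Om)\cap L^m(\Om)$. Then every bounded viscosity solution of
\eqref{eq:main} belongs to $W^{2,q}_{\loc}(\Om)$, and for every
$\Om'\subset\subset\Om$,
\[
\|D^2u\|_{L^q(\Om')}\le C\big(\|u\|_{L^\infty(\Om)}+\|f\|_{L^m(\Om)}\big),
\]
where $C=C(p,\alpha,q,m,\Om',\Om)$. In particular, the $W^{2,2}_{\loc}$
estimate holds for all $1<p<\infty$ with the $L^3$ norm of $f$ on the
right-hand side.
\end{theorem}

The proof follows the main idea of \cite{APR}, which has its origin in the work
of Imbert and Silvestre \cite{IS}. Subtracting a plane changes equation
\eqref{eq:main}, but the homogeneous equations that arise have estimates
independent of the slope, and this is enough for a compactness argument. In
\cite{APR} that argument improves the flatness at a point. Here it controls the
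measure of the set where the flatness is large, and we iterate in the
manner of Caffarelli \cite{Caf} and Caffarelli and Peral \cite{CP}.

The combination of Bochner's identity, the coarea formula and the Gauss--Bonnet
theorem is due to Stern \cite{Stern}, who used it for harmonic maps in the study
of scalar curvature; see also \cite{BKKS}. It has been applied to
$p$-capacitary potentials with $p<3$, whose level surfaces are closed, to prove
geometric inequalities \cite{AMMO,BPP}. What we add is a local inequality for
any function whose deviations from planes obey the maximum principle
(Lemma \ref{lem:average}), and its use in regularity theory. The argument is
special to $\R^3$. It does not decide the case $n\ge4$, and we do not claim that
$q_0$ is optimal.

Section \ref{sec:prel} contains notation and the results we quote. Theorems
\ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:hom}, and Theorem
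\ref{thm:3} in Section \ref{sec:inhom}. A stability argument is postponed to
Appendix \ref{app}.

\section{Preliminaries}\label{sec:prel}

All balls are in $\R^3$, and $|X|$ is the Frobenius norm of a matrix $X$. We put
\[
A(\xi):=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}\quad(\xi\ne0),\qquad
\lambda:=\min(1,p-1),\quad\Lambda:=\max(1,p-1).
\]
The Pucci operators $\M^+(X)$ and $\M^-(X)$ are the supremum and the infimum of
$\tr(AX)$ over symmetric matrices $A$ with eigenvalues in $[\lambda,\Lambda]$.
For a continuous $g\ge0$ we write $v\in\PP(g)$ if $v$ is continuous and
\[
\M^+(D^2v)\ge-g,\qquad \M^-(D^2v)\le g
\]
in the viscosity sense. This class is invariant under the addition of affine
functions.

\begin{definition}
A continuous function $u$ is a viscosity solution of \eqref{eq:main} if the
following holds. Whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum
at $x$, we have $-\tr(A(\zeta)D^2\varphi(x))\le f(x)$. Here $\zeta=D\varphi(x)$
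if $D\varphi(x)\neq0$, and otherwise the inequality is required for some unit
vector $\zeta$. At a local minimum the reverse inequality holds in the same sense.
\end{definition}

This is the definition used in \cite{APR}. Solutions belong to $\PP(|f|)$. By
\cite{JLM}, a continuous function is $p$-harmonic if and only if it satisfies
these inequalities with $f=0$, and it suffices to test when $D\varphi(x)\ne0$.

We use the following classical facts \cite{Ural,DiB,Lewis,Tolk}. There is
$\alpha\in(0,1)$ such that
\begin{equation}\label{eq:holder}
\|Du\|_{C^{0,\alpha}(B_1)}\le C(p,\alpha)\|u\|_{L^\infty(B_2)}
\end{equation}
for all $p$-harmonic functions in $B_2$. If $u$ is $p$-harmonic in $\Om$ and
$B\subset\subset\Om$ is a ball, the solutions $u_\delta\in u+W_0^{1,p}(B)$ of
\begin{equation}\label{eq:reg}
\diver\big((|Du_\delta|^2+\delta^2)^{\frac{p-2}2}Du_\delta\big)=0
\end{equation}
are in $C^\infty(B)$ and converge to $u$ in $C^1_{\loc}(B)$ as $\delta\to0$.

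\begin{theorem}[{\cite[Theorem 1.1 and Lemma 3.2]{APR}}]\label{thm:APR}
Let $1<p<\infty$.
\begin{enumerate}[\rm(i)]
\item If $f$ is continuous, viscosity solutions of \eqref{eq:main} are in $C^1(\Om)$.
\item There are $\beta_1>0$ and $C$, depending only on $p$, with the following
property. If $\osc_{B_1}h\le1$ and $h+\ell\cdot x$ is $p$-harmonic in $B_1$ for
some $\ell\in\R^3$, then $\|Dh\|_{C^{0,\beta_1}(B_{1/2})}\le C$.
\end{enumerate}
\end{theorem}

We measure second derivatives by the flatness at all scales, as in \cite{Cal}.
For a continuous function $v$ let
\[
\omega_v(x,r):=\frac1{r^2}\inf_{\ell\in\R^3}\ \osc_{y\in B_r(x)}\big(v(y)-\ell\cdot y\big),
\qquad
\Theta_\rho v(x):=\sup_{0<r\le\rho}\omega_v(x,r).
\]
Both quantities are subadditive in $v$ and do not change when an affine function
is added. The first is continuous in $x$, so the second is lower semicontinuous.
If $P$ is a polynomial of degree at most two, then $\omega_P$ is a constant.
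Also,
\begin{equation}\label{eq:incl}
\omega_v(x,r)\le(R/r)^2\,\omega_v(y,R)\qquad\text{if }B_r(x)\subset B_R(y).
\end{equation}

\begin{lemma}\label{lem:theta}
Let $v\in C(\overline B_2)$, $x\in B_1$ and $0<\rho\le1$.
\begin{enumerate}[\rm(i)]
\item If $1<q<\infty$, then $\|D^2v\|_{L^q(B_1)}\le C\|\Theta_1v\|_{L^q(B_1)}$.
\item If $v$ is differentiable at $x$, then
$|Dv(x)|\le4\rho\,\Theta_1v(x)+2\rho^{-1}\|v\|_{L^\infty(B_2)}$.
\item If $v\in W^{2,2}(B_2)$, then
$\omega_v(x,\rho)^2\le C\rho^{-3}\int_{B_\rho(x)}|D^2v|^2\,dy$.
\end{enumerate}
\end{lemma}

\begin{proof}
Second differences vanish on affine functions. Hence, for $|y|\le1$, both
\[
|v(x+y)-2v(x)+v(x-y)|\quad\text{and}\quad|v(x+y)-2v(x+y/2)+v(x)|
\]
are at most $2|y|^2\Theta_1v(x)$. The first bound controls the pure second
distributional derivatives in every direction, which gives (i). By the second,
the difference quotients of $v$ at $x$ with steps $y$ and $y/2$ differ by at most
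$2|y|\Theta_1v(x)$. Summing over $|y|=2^{-j}\rho$ gives (ii). Part (iii) follows
from the Poincar\'e inequality and the embedding $W^{2,2}\subset C^0$ in $\R^3$.
\end{proof}

Finally we need three results on uniformly elliptic inequalities. They are
Theorem 3.2, Proposition 4.10 and Lemma 7.8 of \cite{CC}, after scaling and
covering. The last one goes back to Lin \cite{Lin}.

\begin{theorem}\label{thm:CC}
Let $g\ge0$ be bounded and continuous. The following statements hold with
positive constants $C$, $\tau$ depending only on $p$.
\begin{enumerate}[\rm(i)]
\item Let $v\in C(\overline B_r)$ satisfy $\M^+(D^2v)\ge-g$ in $B_r$ and $v\le0$
on $\partial B_r$. Then $\max v\le Cr\|g\|_{L^3(\mathcal C)}$. Here
$\mathcal C\subset B_r$ is the set where $v$ agrees with the concave envelope in
$B_{2r}$ of $v^+$, extended by zero.
\item If $v\in\PP(g)$ in $B_1$, then
$\|v\|_{C^{0,\tau}(B_{1/2})}\le C(\|v\|_{L^\infty(B_1)}+\|g\|_{L^3(B_1)})$.
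\item If $v\in\PP(g)$ in $B_{3r}(x_0)$, then for all $t>0$,
\[
\big|\{x\in B_r(x_0):\Theta_rv(x)>t\}\big|\le Cr^3
\bigg(\frac{\omega_v(x_0,3r)+r^{-1}\|g\|_{L^3(B_{3r}(x_0))}}{t}\bigg)^{\tau}.
\]
\end{enumerate}
\end{theorem}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:hom}

In the first subsection we prove an integral inequality that uses only the
maximum principle. The equation enters in the second subsection, and the higher
integrability is derived in the third.

\subsection{Level surfaces of the deviations from planes}

For a smooth function $v$ we write
\[
S(v):=|D^2v|^2-(\Delta v)^2,\qquad X(v):=D^2v\,Dv-\Delta v\,Dv .
\]
Where $Dv\ne0$, let $\nu:=Dv/|Dv|$ and
\[
Q(v):=|D^2v\,\nu|^2-\Delta v\,\Delta_\infty^Nv .
\]
Direct differentiation gives $\diver X=S$ and $X\cdot D|Dv|=|Dv|\,Q$. Therefore
\begin{equation}\label{eq:div}
\diver\big(\psi(|Dv|)X\big)=\psi(|Dv|)\,S+|Dv|\,\psi'(|Dv|)\,Q
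\end{equation}
for smooth $\psi$. Note also that $|X|\le C|D^2v||Dv|$.

Split the Hessian into $a:=\Delta^N_\infty v$, the vector $b:=D^2v\,\nu-a\nu$,
and the restriction $T$ of the quadratic form $D^2v$ to the plane $\nu^\perp$.
Then
\begin{equation}\label{eq:Q}
Q=|b|^2-a\tr T,\qquad S=2Q+|T|^2-(\tr T)^2=2Q-2\det T .
\end{equation}
The Gauss curvature of the level surface of $v$ is $K=\det T/|Dv|^2$. Taking
$\psi(s)=1/s$ in \eqref{eq:div} and eliminating $Q$ by \eqref{eq:Q}, we arrive at
the Bochner type identity
\begin{equation}\label{eq:bochner}
\frac{S}{2|Dv|}=K|Dv|+\diver\frac{X}{|Dv|}\qquad\text{on }\{Dv\ne0\}.
\end{equation}

We say that $v$ \emph{obeys the maximum principle} in a ball $B$ if, for every
open $G\subset\subset B$, the maximum and the minimum of $v$ over $\overline G$
are attained on $\partial G$.

\begin{lemma}\label{lem:GB}
Let $v$ be smooth near $\overline B_r$ and obey the maximum principle in $B_r$.
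Assume that the critical points of $v$ in $\overline B_r$ are nondegenerate and do
not lie on $\partial B_r$. Then, with an absolute constant $C$,
\[
\int_{B_r}\frac{S(v)}{|Dv|}\,dx\le
C\int_{\partial B_r}\Big(|D^2v|+\frac{|Dv|}r\Big)\,d\mathcal H^2 .
\]
\end{lemma}

\begin{proof}
There are finitely many critical points, and $1/|Dv|$ is integrable near each of
them. So all terms of \eqref{eq:bochner} are integrable. The field $X/|Dv|$ is
bounded by $C|D^2v|$, so small spheres around the critical points do not
contribute in the divergence theorem. Hence the integral of the last term of
\eqref{eq:bochner} is at most $C\int_{\partial B_r}|D^2v|$. It remains to bound
the integral of $K|Dv|$.

By Sard's theorem, almost every $t$ is a regular value both of $v$ and of
$v|_{\partial B_r}$. For such $t$, the set $\Sigma_t:=\{v=t\}\cap\overline B_r$
is a compact orientable surface. Its boundary $\Gamma_t:=\Sigma_t\cap\partial B_r$
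consists of finitely many closed curves, say $N_t$ of them.

Every component of $\Sigma_t$ has nonempty boundary. Indeed, a closed component
would enclose a domain $G\subset\subset B_r$. The maximum principle would give
$v\equiv t$ in $G$, and $t$ would not be a regular value. A connected compact
surface with nonempty boundary has Euler characteristic at most one, so
$\chi(\Sigma_t)\le N_t$.

Let $k$ be the curvature of $\Gamma_t$ as a curve in $\R^3$, and $k_g$ its
geodesic curvature in $\Sigma_t$. Then $|k_g|\le k$. By Fenchel's theorem every
closed space curve has total curvature at least $2\pi$. The Gauss--Bonnet
theorem (see \cite{doC} for both results) now gives
\begin{equation}\label{eq:GB}
\int_{\Sigma_t}K\,d\mathcal H^2=2\pi\chi(\Sigma_t)-\int_{\Gamma_t}k_g\,ds
\le2\int_{\Gamma_t}k\,ds .
\end{equation}

To estimate $k$, let $\nabla v$ denote the gradient of $v$ along the sphere, and
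parametrize a component of $\Gamma_t$ by arc length as $\gamma$. The vector
$\gamma''$ is orthogonal to $\gamma'$, so it lies in the plane spanned by the
orthogonal vectors $\gamma$ and $\nabla v$. Differentiating $|\gamma|^2=r^2$ and
$v(\gamma)=t$ twice, we find
\[
\gamma''\cdot\frac\gamma r=-\frac1r,\qquad
Dv\cdot\gamma''=-\langle D^2v\,\gamma',\gamma'\rangle .
\]
Thus $|\nabla v\cdot\gamma''|\le|D^2v|+|Dv|/r$, and
\[
k\,|\nabla v|\le|D^2v|+2|Dv|/r .
\]
We integrate \eqref{eq:GB} in $t$ and use the coarea formula in $B_r$ and on
$\partial B_r$:
\[
\int_{B_r}K|Dv|\,dx=\int_\R\int_{\Sigma_t}K\,d\mathcal H^2\,dt
\le2\int_{\partial B_r}\Big(|D^2v|+\frac{2|Dv|}r\Big)\,d\mathcal H^2 .\qedhere
\]
\end{proof}

The quantity $S$ is unchanged when a plane is subtracted. We can therefore
average over the slope, which removes the assumption on the critical points. Put
\[
\phi_\eps(\xi):=(|\xi|^2+\eps^2)^{-1/2},\qquad\eps>0 .
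\]

\begin{lemma}\label{lem:average}
Let $u\in C^\infty(B_2)$, and assume that $u-\ell\cdot x$ obeys the maximum
principle in $B_2$ for every $\ell\in\R^3$. Then for $0<r<2$ and $\eps>0$, with
an absolute constant $C$,
\[
\int_{B_r}\phi_\eps(Du)\,S(u)\,dx\le
C\int_{\partial B_r}\Big(|D^2u|+\frac{|Du|+\eps}r\Big)\,d\mathcal H^2 .
\]
\end{lemma}

\begin{proof}
Almost every $\ell\in\R^3$ is a regular value of the map $Du$ and lies outside
the null set $Du(\partial B_r)$. For such $\ell$, Lemma \ref{lem:GB} applies to
$u-\ell\cdot x$ and gives
\begin{equation}\label{eq:tilt}
\int_{B_r}\frac{S(u)}{|Du-\ell|}\,dx\le
C\int_{\partial B_r}\Big(|D^2u|+\frac{|Du|+|\ell|}r\Big)\,d\mathcal H^2 .
\end{equation}
In $\R^3$ we have $-\Delta\phi_\eps=4\pi\mu_\eps$, where
$\mu_\eps(\ell):=\frac{3\eps^2}{4\pi}(|\ell|^2+\eps^2)^{-5/2}$. Since $\phi_\eps$
vanishes at infinity, it is the Newtonian potential of $\mu_\eps$. Thus
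\[
\int_{\R^3}\frac{\mu_\eps(\ell)}{|\xi-\ell|}\,d\ell=\phi_\eps(\xi),\qquad
\int_{\R^3}\mu_\eps\,d\ell=1,\qquad
\int_{\R^3}|\ell|\,\mu_\eps\,d\ell=2\eps .
\]
Multiply \eqref{eq:tilt} by $\mu_\eps(\ell)$ and integrate. Fubini's theorem
applies because $\phi_\eps$ and $S(u)$ are bounded in $B_r$.
\end{proof}

\subsection{The weighted estimate}

The a priori estimate below allows a variable exponent, with no continuity
assumption on it.

\begin{proposition}\label{prop:apriori}
Let $u\in C^\infty(B_2)$ satisfy
\begin{equation}\label{eq:kappa}
\Delta u+(\kappa(x)-1)\Delta_\infty^Nu=0\qquad\text{on }\{Du\ne0\}
\end{equation}
for some function $\kappa$ with values in $[\lambda,\Lambda]$. Then
\[
\int_{B_1}\frac{|D^2u|^2}{|Du|}\,dx\le C(\lambda,\Lambda)\int_{B_2}|Du|\,dx .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the maximum principle.} The inequalities
$\M^-(D^2u)\le0\le\M^+(D^2u)$ hold on $\{Du\ne0\}$ by \eqref{eq:kappa}. They hold
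almost everywhere on $\{Du=0\}$, since $D^2u=0$ almost everywhere there. By
continuity they hold in all of $B_2$. They involve only the Hessian, so
$u-\ell\cdot x$ obeys the maximum principle for every $\ell$.

Fix a radial nonincreasing $\eta\in C_0^\infty(B_2)$ with $\eta=1$ in $B_1$, and set
\[
R:=\int\big(|D^2u|+|Du|\big)\,\eta\,|D\eta|\,dx<\infty .
\]
We multiply the inequality of Lemma \ref{lem:average} by $-(\eta^2)'(r)\ge0$ and
integrate over $1<r<2$. This gives
\begin{equation}\label{eq:step1}
\int\phi_\eps(Du)\,S\,\eta^2\,dx\le C(R+\eps).
\end{equation}

\textbf{Step 2: the Laplacian.} Equation \eqref{eq:kappa} says that
$\tr T=-\kappa a$. By \eqref{eq:Q},
\begin{equation}\label{eq:Qpos}
Q=|b|^2+\kappa a^2\ge0,\qquad(\Delta u)^2=(\kappa-1)^2a^2\le CQ .
\end{equation}
Identity \eqref{eq:div} with $\psi(s)=(s^2+\eps^2)^{-1/2}$ reads
\[
|Du|^2\ph_{\eps}
\]
\end{proof}
\end{document}
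```

The listing above breaks off inside the proof of Proposition 3.3. The complete paper follows and replaces it.

```latex
\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Second derivatives for the $p$-Laplacian in $\R^3$]
{$W^{2,2}$ regularity for $p$-harmonic functions and the normalized
$p$-Poisson problem in three dimensions}

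\begin{abstract}
We prove that $p$-harmonic functions in $\R^3$ belong to
$W^{2,2}_{\loc}$ for every $1<p<\infty$. The classical range is $p<5$.
In fact $|D^2u|^2/|Du|$ is locally integrable, and $D^2u\in L^q_{\loc}$
for some $q>2$. We also obtain a $W^{2,q}_{\loc}$ estimate with $q>2$
for viscosity solutions of
$$-\Delta_p^Nu=f\qquad\text{in}\quad\Om\subset\R^3,$$
for all $1<p<\infty$ and $f\in C\cap L^3$. Both proofs study the
deviations of a solution from planes, uniformly in the slope. In the
first we apply the Gauss--Bonnet theorem to their level surfaces, and in
the second we use compactness and iteration.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the second derivatives of solutions to
\begin{equation}\label{eq:main}
-\Delta_p^Nu=f\qquad\text{in}\quad\Om\subset\R^3,
\end{equation}
where $1<p<\infty$ and
\[
\Delta_p^Nu:=\Delta u+(p-2)\Delta_\infty^Nu,\qquad
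\Delta_\infty^Nu:=|Du|^{-2}\langle D^2u\,Du,Du\rangle .
\]
For $f=0$ the solutions are the $p$-harmonic functions, that is, the weak
solutions of $\diver(|Du|^{p-2}Du)=0$. They are of class $C^{1,\alpha}$,
and smooth outside their critical set. It is an old question whether they
have square integrable second derivatives across that set. In the plane
they do, for every $p$, see \cite{IM}. In $\R^n$, $n\ge3$, Manfredi and
Weitsman \cite{MW} proved this in 1988 for $1<p<3+\frac2{n-2}$, which is
the range of the Cordes condition. To our knowledge, for large $p$ not even
$W^{2,1}_{\loc}$ regularity was known in any dimension $n\geq 3$.

We settle the question in dimension three.

\begin{theorem}\label{thm:1}
Let $1<p<\infty$ and let $u$ be $p$-harmonic in $\Om\subset\R^3$. Then
$u\in W^{2,2}_{\loc}(\Om)$, and for every ball $B_{2r}\subset\subset\Om$,
\begin{equation}\label{eq:weighted}
\int_{B_r}\frac{|D^2u|^2}{|Du|}\,dx\le\frac{C(p)}{r^2}\int_{B_{2r}}|Du|\,dx .
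\end{equation}
Moreover, $|Du|^\beta Du\in W^{1,2}_{\loc}(\Om)$ for every $\beta\ge-\frac12$.
\end{theorem}

The integrand is understood to be zero on $\{Du=0\}$, where $D^2u=0$ almost
everywhere. Earlier weighted estimates require an exponent $\beta$ that
grows with $p$. Bojarski and Iwaniec \cite{BI} treated $\beta=(p-2)/2$. Dong,
Peng, Zhang and Zhou \cite{DPZZ} and Sarsa \cite{Sarsa} reached
\[
\beta>\frac12\Big(p-3-\frac{p-1}{n-1}\Big),
\]
which for $n=3$ reads $\beta>(p-5)/4$. Very recently Kim \cite{Kim} extended
this range to the endpoint and to an interval below it. The exponent
$-\frac12$ in Theorem \ref{thm:1} does not depend on $p$.

The threshold of \cite{DPZZ,Sarsa} comes from a pointwise inequality whose
worst case is a function with round level surfaces. The maximum principle
forbids closed level surfaces, and in $\R^3$ the Gauss--Bonnet theorem
converts this fact into an integral inequality that is quadratic in $D^2u$.
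We apply the inequality to all the functions $u(x)-\ell\cdot x$ and average
over the slope $\ell$.

Together with the H\"older continuity of the gradient, the weight in
\eqref{eq:weighted} yields integrability above $2$. Throughout the paper
$\alpha\in(0,1)$ is any exponent for which the a priori estimate
\eqref{eq:holder} for $p$-harmonic functions holds, and
\[
q_0:=2+\frac{\alpha}{1-\alpha}>2 .
\]

\begin{theorem}\label{thm:2}
Let $1<p<\infty$ and let $u$ be a bounded $p$-harmonic function in
$\Om\subset\R^3$. Then for every $\Om'\subset\subset\Om$,
\[
\|D^2u\|_{L^{q_0}(\Om')}\le C(p,\alpha,\Om',\Om)\,\|u\|_{L^\infty(\Om)} .
\]
\end{theorem}

For the inhomogeneous equation, Attouchi, Parviainen and Ruosteenoja
\cite{APR} proved $C^{1,\alpha}$ regularity for all $p>1$ and bounded
continuous $f$. The $W^{2,2}$ estimates we know of in dimensions $n\ge3$ rest
on Cordes type conditions and so restrict $p$, see \cite{AR}. The next theorem
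has no such restriction.

\begin{theorem}\label{thm:3}
Let $1<p<\infty$, $3\le m<\infty$, $2\le q<\min(m,q_0)$, and
$f\in C(\Om)\cap L^m(\Om)$. Then every bounded viscosity solution of
\eqref{eq:main} belongs to $W^{2,q}_{\loc}(\Om)$, and for every
$\Om'\subset\subset\Om$,
\[
\|D^2u\|_{L^q(\Om')}\le C\big(\|u\|_{L^\infty(\Om)}+\|f\|_{L^m(\Om)}\big),
\]
where $C=C(p,\alpha,q,m,\Om',\Om)$. In particular, the $W^{2,2}_{\loc}$
estimate holds for all $1<p<\infty$ with the $L^3$ norm of $f$ on the
right-hand side.
\end{theorem}

The proof follows the main idea of \cite{APR}, which has its origin in the work
of Imbert and Silvestre \cite{IS}. Subtracting a plane changes equation
\eqref{eq:main}, but the homogeneous equations that arise have estimates
independent of the slope, and this is enough for a compactness argument. In
\cite{APR} that argument improves the flatness at a point. Here it controls the
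measure of the set where the solution is far from flat, and we iterate in the
manner of Caffarelli \cite{Caf} and Caffarelli and Peral \cite{CP}.

The combination of Bochner's identity, the coarea formula and the Gauss--Bonnet
theorem is due to Stern \cite{Stern}, who used it for harmonic maps in the study
of scalar curvature; see also \cite{BKKS}. It has been applied to
$p$-capacitary potentials with $p<3$, whose level surfaces are closed, to prove
geometric inequalities \cite{AMMO,BPP}. What we add is a local inequality for
any function whose deviations from planes obey the maximum principle
(Lemma \ref{lem:average}), and its use in regularity theory. The argument is
special to $\R^3$. It does not decide the case $n\ge4$, and we do not claim that
$q_0$ is optimal.

Section \ref{sec:prel} contains notation and the results we quote. Theorems
\ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:hom}, and Theorem
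\ref{thm:3} in Section \ref{sec:inhom}. A stability argument is postponed to
Appendix \ref{app}.

\section{Preliminaries}\label{sec:prel}

All balls are in $\R^3$, and $|X|$ is the Frobenius norm of a matrix $X$. We put
\[
A(\xi):=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}\quad(\xi\ne0),\qquad
\lambda:=\min(1,p-1),\quad\Lambda:=\max(1,p-1).
\]
The Pucci operators $\M^+(X)$ and $\M^-(X)$ are the supremum and the infimum of
$\tr(AX)$ over symmetric matrices $A$ with eigenvalues in $[\lambda,\Lambda]$.
For a continuous $g\ge0$ we write $v\in\PP(g)$ if $v$ is continuous and
\[
\M^+(D^2v)\ge-g,\qquad \M^-(D^2v)\le g
\]
in the viscosity sense. This class is invariant under the addition of affine
functions.

\begin{definition}
A continuous function $u$ is a viscosity solution of \eqref{eq:main} if the
following holds. Whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum
at $x$, we have $-\tr(A(\zeta)D^2\varphi(x))\le f(x)$. Here $\zeta=D\varphi(x)$
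if $D\varphi(x)\neq0$, and otherwise the inequality is required for some unit
vector $\zeta$. At a local minimum the reverse inequality holds in the same sense.
\end{definition}

This is equivalent to the definition in \cite{APR}. Solutions belong to
$\PP(|f|)$. By \cite{JLM}, a continuous function is $p$-harmonic if and only if
it satisfies these inequalities with $f=0$, and it suffices to test when
$D\varphi(x)\ne0$.

We use the following classical facts \cite{Ural,DiB,Lewis,Tolk}. There is
$\alpha\in(0,1)$ such that
\begin{equation}\label{eq:holder}
\|Du\|_{C^{0,\alpha}(B_1)}\le C(p,\alpha)\|u\|_{L^\infty(B_2)}
\end{equation}
for all $p$-harmonic functions in $B_2$. If $u$ is $p$-harmonic in $\Om$ and
$B\subset\subset\Om$ is a ball, the solutions $u_\delta\in u+W_0^{1,p}(B)$ of
\begin{equation}\label{eq:reg}
\diver\big((|Du_\delta|^2+\delta^2)^{\frac{p-2}2}Du_\delta\big)=0
\end{equation}
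are in $C^\infty(B)$ and converge to $u$ in $C^1_{\loc}(B)$ as $\delta\to0$.

\begin{theorem}[{\cite[Theorem 1.1 and Lemma 3.2]{APR}}]\label{thm:APR}
Let $1<p<\infty$.
\begin{enumerate}[\rm(i)]
\item If $f$ is continuous, viscosity solutions of \eqref{eq:main} are in $C^1(\Om)$.
\item There are $\beta_1>0$ and $C$, depending only on $p$, with the following
property. If $\osc_{B_1}h\le1$ and $h+\ell\cdot x$ is $p$-harmonic in $B_1$ for
some $\ell\in\R^3$, then $\|Dh\|_{C^{0,\beta_1}(B_{1/2})}\le C$.
\end{enumerate}
\end{theorem}

We measure second derivatives by the flatness at all scales, as in \cite{Cal}.
For a continuous function $v$ let
\[
\omega_v(x,r):=\frac1{r^2}\inf_{\ell\in\R^3}\ \osc_{y\in B_r(x)}\big(v(y)-\ell\cdot y\big),
\qquad
\Theta_\rho v(x):=\sup_{0<r\le\rho}\omega_v(x,r).
\]
Both quantities are subadditive in $v$ and do not change when an affine function
is added. The first is continuous in $x$, so the second is lower semicontinuous.
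If $P$ is a polynomial of degree at most two, then $\omega_P$ is a constant.
Also,
\begin{equation}\label{eq:incl}
\omega_v(x,r)\le(R/r)^2\,\omega_v(y,R)\qquad\text{if }B_r(x)\subset B_R(y).
\end{equation}

\begin{lemma}\label{lem:theta}
Let $v\in C(\overline B_2)$, $x\in B_1$ and $0<\rho\le1$.
\begin{enumerate}[\rm(i)]
\item If $1<q<\infty$, then $\|D^2v\|_{L^q(B_1)}\le C\|\Theta_1v\|_{L^q(B_1)}$.
\item If $v$ is differentiable at $x$, then
$|Dv(x)|\le4\rho\,\Theta_1v(x)+2\rho^{-1}\|v\|_{L^\infty(B_2)}$.
\item If $v\in W^{2,2}(B_2)$, then
$\omega_v(x,\rho)^2\le C\rho^{-3}\int_{B_\rho(x)}|D^2v|^2\,dy$.
\end{enumerate}
\end{lemma}

\begin{proof}
Second differences vanish on affine functions. Hence, for $|y|\le1$, both
\[
|v(x+y)-2v(x)+v(x-y)|\quad\text{and}\quad|v(x+y)-2v(x+y/2)+v(x)|
\]
are at most $2|y|^2\Theta_1v(x)$. The first bound controls the pure second
distributional derivatives in every direction, which gives (i). By the second,
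the difference quotients of $v$ at $x$ with steps $y$ and $y/2$ differ by at most
$2|y|\Theta_1v(x)$. Summing over $|y|=2^{-j}\rho$ gives (ii). Part (iii) follows
from the Poincar\'e inequality and the embedding $W^{2,2}\subset C^0$ in $\R^3$.
\end{proof}

Finally we need three results on uniformly elliptic inequalities. They are
Theorem 3.2, Proposition 4.10 and Lemma 7.8 of \cite{CC}, after scaling and
covering. The last one goes back to Lin \cite{Lin}.

\begin{theorem}\label{thm:CC}
Let $g\ge0$ be bounded and continuous. The following statements hold with
positive constants $C$, $\tau$ depending only on $p$.
\begin{enumerate}[\rm(i)]
\item Let $v\in C(\overline B_r)$ satisfy $\M^+(D^2v)\ge-g$ in $B_r$ and $v\le0$
on $\partial B_r$. Then $\max v\le Cr\|g\|_{L^3(\mathcal C)}$. Here
$\mathcal C\subset B_r$ is the set where $v$ agrees with the concave envelope in
$B_{2r}$ of $v^+$, extended by zero.
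\item If $v\in\PP(g)$ in $B_1$, then
$\|v\|_{C^{0,\tau}(B_{1/2})}\le C(\|v\|_{L^\infty(B_1)}+\|g\|_{L^3(B_1)})$.
\item If $v\in\PP(g)$ in $B_{3r}(x_0)$, then for all $t>0$,
\[
\big|\{x\in B_r(x_0):\Theta_rv(x)>t\}\big|\le Cr^3
\bigg(\frac{\omega_v(x_0,3r)+r^{-1}\|g\|_{L^3(B_{3r}(x_0))}}{t}\bigg)^{\tau}.
\]
\end{enumerate}
\end{theorem}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:hom}

In the first subsection we prove an integral inequality that uses only the
maximum principle. The equation enters in the second subsection, and the higher
integrability is derived in the third.

\subsection{Level surfaces of the deviations from planes}

For a smooth function $v$ we write
\[
S(v):=|D^2v|^2-(\Delta v)^2,\qquad X(v):=D^2v\,Dv-\Delta v\,Dv .
\]
Where $Dv\ne0$, let $\nu:=Dv/|Dv|$ and
\[
Q(v):=|D^2v\,\nu|^2-\Delta v\,\Delta_\infty^Nv .
\]
Direct differentiation gives $\diver X=S$ and $X\cdot D|Dv|=|Dv|\,Q$. Therefore
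\begin{equation}\label{eq:div}
\diver\big(\psi(|Dv|)X\big)=\psi(|Dv|)\,S+|Dv|\,\psi'(|Dv|)\,Q
\end{equation}
for smooth $\psi$. Note also that $|X|\le C|D^2v||Dv|$.

Split the Hessian into $a:=\Delta^N_\infty v$, the vector $b:=D^2v\,\nu-a\nu$,
and the restriction $T$ of the quadratic form $D^2v$ to the plane $\nu^\perp$.
Then
\begin{equation}\label{eq:Q}
Q=|b|^2-a\tr T,\qquad S=2Q+|T|^2-(\tr T)^2=2Q-2\det T .
\end{equation}
The Gauss curvature of the level surface of $v$ is $K=\det T/|Dv|^2$. Taking
$\psi(s)=1/s$ in \eqref{eq:div} and eliminating $Q$ by \eqref{eq:Q}, we arrive at
the Bochner type identity
\begin{equation}\label{eq:bochner}
\frac{S}{2|Dv|}=K|Dv|+\diver\frac{X}{|Dv|}\qquad\text{on }\{Dv\ne0\}.
\end{equation}

We say that $v$ \emph{obeys the maximum principle} in a ball $B$ if, for every
open $G\subset\subset B$, the maximum and the minimum of $v$ over $\overline G$
are attained on $\partial G$.

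\begin{lemma}\label{lem:GB}
Let $v$ be smooth near $\overline B_r$ and obey the maximum principle in $B_r$.
Assume that the critical points of $v$ in $\overline B_r$ are nondegenerate and do
not lie on $\partial B_r$. Then, with an absolute constant $C$,
\[
\int_{B_r}\frac{S(v)}{|Dv|}\,dx\le
C\int_{\partial B_r}\Big(|D^2v|+\frac{|Dv|}r\Big)\,d\mathcal H^2 .
\]
\end{lemma}

\begin{proof}
There are finitely many critical points, and $1/|Dv|$ is integrable near each of
them. So all terms of \eqref{eq:bochner} are integrable. The field $X/|Dv|$ is
bounded by $C|D^2v|$, so small spheres around the critical points do not
contribute in the divergence theorem. Hence the integral of the last term of
\eqref{eq:bochner} is at most $C\int_{\partial B_r}|D^2v|$. It remains to bound
the integral of $K|Dv|$.

By Sard's theorem, almost every $t$ is a regular value both of $v$ and of
$v|_{\partial B_r}$. For such $t$, the set $\Sigma_t:=\{v=t\}\cap\overline B_r$
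is a compact orientable surface. Its boundary $\Gamma_t:=\Sigma_t\cap\partial B_r$
consists of finitely many closed curves, say $N_t$ of them.

Every component of $\Sigma_t$ has nonempty boundary. Indeed, a closed component
would enclose a domain $G\subset\subset B_r$. The maximum principle would give
$v\equiv t$ in $G$, and $t$ would not be a regular value. A connected compact
surface with nonempty boundary has Euler characteristic at most one, so
$\chi(\Sigma_t)\le N_t$.

Let $k$ be the curvature of $\Gamma_t$ as a curve in $\R^3$, and $k_g$ its
geodesic curvature in $\Sigma_t$. Then $|k_g|\le k$. By Fenchel's theorem every
closed space curve has total curvature at least $2\pi$. The Gauss--Bonnet
theorem (see \cite{doC} for both results) now gives
\begin{equation}\label{eq:GB}
\int_{\Sigma_t}K\,d\mathcal H^2=2\pi\chi(\Sigma_t)-\int_{\Gamma_t}k_g\,ds
\le2\int_{\Gamma_t}k\,ds .
\end{equation}

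To estimate $k$, let $\nabla v$ denote the gradient of $v$ along the sphere, and
parametrize a component of $\Gamma_t$ by arc length as $\gamma$. The vector
$\gamma''$ is orthogonal to $\gamma'$, so it lies in the plane spanned by the
orthogonal vectors $\gamma$ and $\nabla v$. Differentiating $|\gamma|^2=r^2$ and
$v(\gamma)=t$ twice, we find
\[
\gamma''\cdot\frac\gamma r=-\frac1r,\qquad
Dv\cdot\gamma''=-\langle D^2v\,\gamma',\gamma'\rangle .
\]
Thus $|\nabla v\cdot\gamma''|\le|D^2v|+|Dv|/r$, and
\[
k\,|\nabla v|\le|D^2v|+2|Dv|/r .
\]
We integrate \eqref{eq:GB} in $t$ and use the coarea formula in $B_r$ and on
$\partial B_r$:
\[
\int_{B_r}K|Dv|\,dx=\int_\R\int_{\Sigma_t}K\,d\mathcal H^2\,dt
\le2\int_{\partial B_r}\Big(|D^2v|+\frac{2|Dv|}r\Big)\,d\mathcal H^2 .\qedhere
\]
\end{proof}

The quantity $S$ is unchanged when a plane is subtracted. We can therefore
average over the slope, which removes the assumption on the critical points. Put
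\[
\phi_\eps(\xi):=(|\xi|^2+\eps^2)^{-1/2},\qquad\eps>0 .
\]

\begin{lemma}\label{lem:average}
Let $u\in C^\infty(B_2)$, and assume that $u-\ell\cdot x$ obeys the maximum
principle in $B_2$ for every $\ell\in\R^3$. Then for $0<r<2$ and $\eps>0$, with
an absolute constant $C$,
\[
\int_{B_r}\phi_\eps(Du)\,S(u)\,dx\le
C\int_{\partial B_r}\Big(|D^2u|+\frac{|Du|+\eps}r\Big)\,d\mathcal H^2 .
\]
\end{lemma}

\begin{proof}
Almost every $\ell\in\R^3$ is a regular value of the map $Du$ and lies outside
the null set $Du(\partial B_r)$. For such $\ell$, Lemma \ref{lem:GB} applies to
$u-\ell\cdot x$ and gives
\begin{equation}\label{eq:tilt}
\int_{B_r}\frac{S(u)}{|Du-\ell|}\,dx\le
C\int_{\partial B_r}\Big(|D^2u|+\frac{|Du|+|\ell|}r\Big)\,d\mathcal H^2 .
\end{equation}
In $\R^3$ we have $-\Delta\phi_\eps=4\pi\mu_\eps$, where
$\mu_\eps(\ell):=\frac{3\eps^2}{4\pi}(|\ell|^2+\eps^2)^{-5/2}$. Since $\phi_\eps$
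vanishes at infinity, it is the Newtonian potential of $\mu_\eps$. We have
\[
\int_{\R^3}\frac{\mu_\eps(\ell)}{|\xi-\ell|}\,d\ell=\phi_\eps(\xi),\qquad
\int_{\R^3}\mu_\eps\,d\ell=1,\qquad
\int_{\R^3}|\ell|\,\mu_\eps\,d\ell=2\eps .
\]
Multiply \eqref{eq:tilt} by $\mu_\eps(\ell)$ and integrate. Fubini's theorem
applies because $\phi_\eps$ and $S(u)$ are bounded in $B_r$.
\end{proof}

\subsection{The weighted estimate}

The a priori estimate below allows a variable exponent, with no continuity
assumption on it.

\begin{proposition}\label{prop:apriori}
Let $u\in C^\infty(B_2)$ satisfy
\begin{equation}\label{eq:kappa}
\Delta u+(\kappa(x)-1)\Delta_\infty^Nu=0\qquad\text{on }\{Du\ne0\}
\end{equation}
for some function $\kappa$ with values in $[\lambda,\Lambda]$. Then
\[
\int_{B_1}\frac{|D^2u|^2}{|Du|}\,dx\le C(\lambda,\Lambda)\int_{B_2}|Du|\,dx .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the maximum principle.} The inequalities
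$\M^-(D^2u)\le0\le\M^+(D^2u)$ hold on $\{Du\ne0\}$ by \eqref{eq:kappa}. They hold
almost everywhere on $\{Du=0\}$, since $D^2u=0$ almost everywhere there. By
continuity they hold in all of $B_2$. They involve only the Hessian, so
$u-\ell\cdot x$ obeys the maximum principle for every $\ell$.

Fix a radial nonincreasing $\eta\in C_0^\infty(B_2)$ with $\eta=1$ in $B_1$, and set
\[
R:=\int\big(|D^2u|+|Du|\big)\,\eta\,|D\eta|\,dx<\infty .
\]
We multiply the inequality of Lemma \ref{lem:average} by $-(\eta^2)'(r)\ge0$ and
integrate over $1<r<2$. This gives
\begin{equation}\label{eq:step1}
\int\phi_\eps(Du)\,S\,\eta^2\,dx\le C(R+\eps).
\end{equation}

\textbf{Step 2: the Laplacian.} Equation \eqref{eq:kappa} says that
$\tr T=-\kappa a$. By \eqref{eq:Q},
\begin{equation}\label{eq:Qpos}
Q=|b|^2+\kappa a^2\ge0,\qquad(\Delta u)^2=(\kappa-1)^2a^2\le CQ .
\end{equation}
Identity \eqref{eq:div} with $\psi(s)=(s^2+\eps^2)^{-1/2}$ reads
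\[
\phi_\eps(Du)^3\,|Du|^2Q=\phi_\eps(Du)\,S-\diver\big(\phi_\eps(Du)X\big).
\]
It holds in all of $B_2$, since $|Du|^2Q$ is a polynomial in $Du$ and $D^2u$. We
multiply by $\eta^2$ and integrate by parts. Using \eqref{eq:step1} and
$|\phi_\eps(Du)X|\le C|D^2u|$, we get
\[
\int\phi_\eps(Du)^3\,|Du|^2Q\,\eta^2\,dx\le C(R+\eps).
\]
As $\eps\downarrow0$, monotone convergence and \eqref{eq:Qpos} give
\begin{equation}\label{eq:step2}
\int\frac{(\Delta u)^2}{|Du|}\,\eta^2\,dx\le C\int\frac Q{|Du|}\,\eta^2\,dx\le CR .
\end{equation}

\textbf{Step 3: the full Hessian.} Since $|D^2u|^2=S+(\Delta u)^2$, estimates
\eqref{eq:step1} and \eqref{eq:step2} imply
$\int\phi_\eps(Du)|D^2u|^2\eta^2\,dx\le C(R+\eps)$. Letting $\eps\downarrow0$,
\[
J:=\int\frac{|D^2u|^2}{|Du|}\,\eta^2\,dx\le CR<\infty .
\]
On the other hand, by the Cauchy--Schwarz inequality,
\[
R\le CJ^{1/2}\Big(\int_{B_2}|Du|\,dx\Big)^{1/2}+C\int_{B_2}|Du|\,dx .
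\]
Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By scaling let $r=1$. Choose a ball $B$ with
$B_2\subset\subset B\subset\subset\Om$, and let $u_\delta$ solve \eqref{eq:reg} in
$B$. Then $u_\delta$ satisfies \eqref{eq:kappa} with
\[
\kappa=1+(p-2)\frac{|Du_\delta|^2}{|Du_\delta|^2+\delta^2}\in[\lambda,\Lambda].
\]
Since $Du_\delta\to Du$ uniformly in $B_2$, Proposition \ref{prop:apriori} shows
that $D^2u_\delta$ is bounded in $L^2(B_1)$. Hence $u\in W^{2,2}(B_1)$ and
$D^2u_\delta\rightharpoonup D^2u$. For fixed $\eps>0$ we also have
\[
(|Du_\delta|+\eps)^{-1/2}D^2u_\delta\rightharpoonup(|Du|+\eps)^{-1/2}D^2u
\qquad\text{in }L^2(B_1).
\]
Weak lower semicontinuity, followed by $\eps\downarrow0$, gives
\eqref{eq:weighted}.

By \eqref{eq:weighted}, the fields $(|Du|+\eps)^{-1/2}Du$ are bounded in
$W^{1,2}(B_1)$. So their uniform limit $V=|Du|^{-1/2}Du$ is in $W^{1,2}(B_1)$. For
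$\beta\ge-\frac12$, the field $|Du|^\beta Du=|V|^{2\beta+1}V$ is a locally
Lipschitz function of the bounded field $V$.
\end{proof}

\subsection{Higher integrability}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By scaling and covering, we may assume that $u$ is $p$-harmonic in $B_4$ with
$|u|\le1$, and estimate $D^2u$ in $B_1$. By \eqref{eq:holder},
$\|Du\|_{C^{0,\alpha}(B_2)}\le L=L(p,\alpha)$.

Let $x\in B_1$ with $\mu:=|Du(x)|>0$, and put $\rho:=(\mu/2L)^{1/\alpha}\le1/2$. In
$B_\rho(x)$ we have $\mu/2\le|Du|\le3\mu/2$ and
$\rho^\alpha[Du]_{C^{0,\alpha}}\le\mu/2$. So $u$ is a classical solution of
$\tr(A(Du)D^2u)=0$ there, and the scaled $C^{0,\alpha}$ norm of the coefficients is
bounded in terms of $p$. The interior Schauder estimate \cite[Theorem 6.2]{GT}
gives
\[
|D^2u(x)|\le C\rho^{-2}\osc_{B_\rho(x)}u\le C\mu/\rho=C|Du(x)|^{-\frac{1-\alpha}\alpha}.
\]
Therefore $|D^2u|^{q_0}\le C|D^2u|^2/|Du|$ on $B_1\cap\{Du\ne0\}$, and Theorem
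\ref{thm:1} applies.
\end{proof}

\section{Second derivative estimates when $f\in C(\Om)\cap L^m(\Om)$}\label{sec:inhom}

In this section we prove Theorem \ref{thm:3}. We first show that the estimate of
Theorem \ref{thm:2} holds for deviations from planes, uniformly in the slope
(Lemma \ref{lem:uniform}). By compactness this gives a measure estimate for
solutions with small $f$ (Lemma \ref{lem:density}), which we then iterate.

\subsection{Estimates uniform in the slope}

\begin{lemma}\label{lem:uniform}
Let $h\in C(B_4)$ with $|h|\le17$. Assume that either
\begin{enumerate}[\rm(a)]
\item $h+\ell\cdot x$ is $p$-harmonic in $B_4$ for some $\ell\in\R^3$, or
\item $\tr(A(e)D^2h)=0$ in $B_4$ for some unit vector $e$.
\end{enumerate}
Then $h\in W^{2,q_0}(B_2)$ and $\int_{B_1}(\Theta_1h)^{q_0}\,dx\le C_0$, where
$C_0=C_0(p,\alpha)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:theta}(iii) and the Hardy--Littlewood maximal theorem in
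$L^{q_0/2}$, it suffices to bound $D^2h$ in $L^{q_0}(B_2)$. Case (b) is classical.

In case (a), Theorem \ref{thm:APR}(ii) and a covering argument give
$\|Dh\|_{C^{0,\beta_1}(B_3)}\le L$, with $L=L(p)$ independent of $\ell$. If
$|\ell|\le2L$, we apply Theorem \ref{thm:2} to $h+\ell\cdot x$. If $|\ell|>2L$, then
$|Dh+\ell|\ge L$ in $B_3$. In that case $\tr(A(Dh+\ell)D^2h)=0$, with coefficients
bounded in $C^{0,\beta_1}(B_3)$ in terms of $p$, and Schauder's estimate bounds
$D^2h$ in $L^\infty(B_2)$.
\end{proof}

The difference of two solutions need not belong to a Pucci class. We will compare
with quadratic polynomials instead. Recall that $Du$ is continuous by Theorem
\ref{thm:APR}(i).

\begin{lemma}\label{lem:freeze}
Let $u$ be a viscosity solution of \eqref{eq:main}, let $P$ be a polynomial of
degree at most two, and let $s>0$ and $\xi\ne0$. Put
\[
\gamma:=\tr(A(\xi)D^2P),\qquad d(x):=\min\{1,|sDu(x)-\xi|\}.
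\]
Then $v=u-P$ satisfies, in the viscosity sense,
\[
\M^+(D^2v)\ge-\gamma-|f|-Cd,\qquad\M^-(D^2v)\le-\gamma+|f|+Cd,
\]
where $C$ depends only on $p$, $\xi$ and $D^2P$.
\end{lemma}

\begin{proof}
Suppose that $v-\varphi$ has a local maximum at $x$. Then
$D(P+\varphi)(x)=Du(x)$, and
\[
\M^+(D^2\varphi(x))\ge\tr(A(\zeta)D^2\varphi(x))\ge-f(x)-\tr(A(\zeta)D^2P),
\]
where we may take $\zeta=sDu(x)$ if $Du(x)\ne0$. The map $A$ is bounded, and it is
Lipschitz near $\xi$. Hence $|A(\zeta)-A(\xi)|\le Cd(x)$. This also holds when
$Du(x)=0$, because then $d(x)=\min\{1,|\xi|\}>0$. The second inequality is proved
in the same way.
\end{proof}

\begin{lemma}\label{lem:density}
For every $M\ge1$ there is $\eps_0=\eps_0(p,\alpha,M)>0$ with the following
property. If $f$ is continuous and $u$ is a viscosity solution of \eqref{eq:main}
in $B_4$, with $\omega_u(0,4)\le1$ and $\|f\|_{L^3(B_4)}\le\eps_0$, then
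\[
\big|\{x\in B_1:\Theta_1u(x)>M+1\}\big|\le2C_0M^{-q_0}.
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for solutions $u_k$ with
$\omega_{u_k}(0,4)\le1$ and $\|f_k\|_{L^3(B_4)}\to0$.

\textbf{Step 1: the limit.} Choose $\ell_k\in\R^3$ and $c_k\in\R$ so that
$w_k:=u_k-\ell_k\cdot x-c_k$ satisfies $|w_k|\le17$ in $B_4$. Put
$s_k:=(1+|\ell_k|)^{-1}$. Since $w_k\in\PP(|f_k|)$, Theorem \ref{thm:CC}(ii)
provides a subsequence along which
\begin{equation}\label{eq:conv}
w_k\to h\ \text{ locally uniformly in }B_4,\qquad s_k\to s,\qquad s_k\ell_k\to e .
\end{equation}
Here $s+|e|=1$. In Appendix \ref{app} we show that $h$ satisfies (a) of Lemma
\ref{lem:uniform} with $\ell=e/s$ if $s>0$, and (b) if $s=0$. In particular
$h\in C^1(B_4)$, and on the open set $U:=\{sDh+e\ne0\}$ it is a smooth solution of
\[
\tr\big(A(sDh+e)D^2h\big)=0 .
\]

By Lemma \ref{lem:theta}(ii), in $B_1$ and for every $\rho\in(0,1]$,
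\[
|Dw_k-Dh|\le4\rho\,(\Theta_1w_k+\Theta_1h)+2\rho^{-1}\|w_k-h\|_{L^\infty(B_2)} .
\]
By Theorem \ref{thm:CC}(iii), $|\{\Theta_1w_k>t\}\cap B_1|\le Ct^{-\tau}$ uniformly
in $k$. It follows that $Dw_k\to Dh$ in measure in $B_1$, and so
\begin{equation}\label{eq:measure}
s_kDu_k\to sDh+e\qquad\text{in measure in }B_1 .
\end{equation}

\textbf{Step 2: small scales.} For almost every $x_0\in B_1$ there is a polynomial
$P$ of degree at most two such that
\begin{equation}\label{eq:taylor}
\omega_{h-P}(x_0,r)\to0\qquad\text{as }r\to0 .
\end{equation}
If $x_0\in U$, we take the Taylor polynomial of $h$. Outside $U$ the gradient $Dh$
is constant, so $D^2h=0$ almost everywhere there. At the Lebesgue points of
$|D^2h|^2$ where $D^2h=0$ we take $P=0$ and use Lemma \ref{lem:theta}(iii).

Let $E$ be the set of these points $x_0$ at which $\Theta_1h(x_0)\le M$. By Lemma
\ref{lem:uniform},
\begin{equation}\label{eq:E}
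|B_1\setminus E|\le C_0M^{-q_0}.
\end{equation}
Fix $\sigma>0$ and $x_0\in E$. We claim that for all sufficiently small $r$,
\begin{equation}\label{eq:claim}
\limsup_{k\to\infty}\big|\{x\in B_r(x_0):\Theta_rw_k(x)>M+1\}\big|\le\sigma|B_r| .
\end{equation}

If $x_0\notin U$, then $w_k-P\in\PP(g_k)$ with $g_k=|f_k|$. If $x_0\in U$, we apply
Lemma \ref{lem:freeze} with $\xi=sDh(x_0)+e$, for which $\gamma=0$. This gives
$w_k-P\in\PP(g_k)$ with
\[
g_k=|f_k|+C\min\{1,|s_kDu_k-\xi|\}.
\]
In both cases, if $B_{3r}(x_0)\subset B_1$, then \eqref{eq:conv},
\eqref{eq:measure} and bounded convergence give
\begin{multline*}
\limsup_{k\to\infty}\Big(\omega_{w_k-P}(x_0,3r)+r^{-1}\|g_k\|_{L^3(B_{3r}(x_0))}\Big)\\
\le\omega_{h-P}(x_0,3r)+C\sup_{B_{3r}(x_0)}|Dh-Dh(x_0)| .
\end{multline*}
The right-hand side tends to zero with $r$. By \eqref{eq:taylor}, the constant
$\omega_P$ is the limit of $\omega_h(x_0,r)$ as $r\to0$, so it is at most $M$. Hence
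$\Theta_rw_k\le M+\Theta_r(w_k-P)$. Theorem \ref{thm:CC}(iii), applied to $w_k-P$
with $t=1$, now gives \eqref{eq:claim}.

\textbf{Step 3: the remaining scales.} By the Vitali covering theorem there are
finitely many disjoint balls $B_{r_j}(x_j)\subset B_1$ that satisfy
\eqref{eq:claim} and cover $E$ up to a set of measure at most $\sigma$. By uniform
convergence, for large $k$ we have
\[
\omega_{w_k}(x,r)\le\omega_h(x,r)+1\le M+1
\qquad\text{for }x\in E,\quad\min_jr_j\le r\le1 .
\]
Together with \eqref{eq:E} and \eqref{eq:claim}, this yields
\[
\limsup_{k\to\infty}\big|\{x\in B_1:\Theta_1w_k(x)>M+1\}\big|
\le C_0M^{-q_0}+\sigma(1+|B_1|).
\]
Since $\Theta_1w_k=\Theta_1u_k$ and $\sigma$ is arbitrary, we have a contradiction.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:3}]
By scaling and covering we may assume that $B_4\subset\subset\Om$ and
$\|u\|_{L^\infty(B_4)}+\|f\|_{L^m(B_4)}\le1$. By Lemma \ref{lem:theta}(i), it is
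enough to bound $\Theta_1u$ in $L^q(B_1)$. Let $\mathbf M$ be the Hardy--Littlewood
maximal operator, and set
\[
E_t:=\{x\in B_1:\Theta_1u(x)>t\},\qquad
F_t:=\{x\in B_1:\mathbf M(|f|^m\chi_{B_4})(x)>t^m\}.
\]
The set $E_t$ is open, and $|F_t|\le Ct^{-m}$. Since $q<q_0$, we can fix $M\ge4$ so
that $N:=2(M+1)$ and $\theta:=2C_0M^{-q_0}$ satisfy
\begin{equation}\label{eq:M}
1000\,\theta N^q\le\tfrac12 .
\end{equation}
Let $\eps_0$ be given by Lemma \ref{lem:density}, and put $\delta:=\eps_0/5$.

\textbf{Step 1.} We show that for $x\in B_1$, $0<r\le1/5$ and $t\ge2$,
\begin{equation}\label{eq:impl}
|E_{Nt}\cap B_r(x)|\ge\theta|B_r|\quad\Longrightarrow\quad
B_r(x)\cap B_1\subset E_t\cup F_{\delta t}.
\end{equation}
Suppose that some $y\in B_r(x)\cap B_1$ lies outside $E_t\cup F_{\delta t}$. The
function $\tilde u(z):=u(x+rz)/(2tr^2)$ solves \eqref{eq:main} in $B_4$ with
right-hand side $\tilde f(z):=f(x+rz)/(2t)$. Since $B_{4r}(x)\subset B_{5r}(y)$,
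inequality \eqref{eq:incl} and H\"older's inequality give
\[
\omega_{\tilde u}(0,4)\le\tfrac{25}{32},\qquad
\|\tilde f\|_{L^3(B_4)}\le\tfrac12|B_5|^{1/3}\delta\le\eps_0 .
\]
By Lemma \ref{lem:density},
\[
\big|\{z\in B_r(x):\Theta_ru(z)>Nt\}\big|\le\theta r^3<\theta|B_r| .
\]
Larger radii do not contribute. Indeed, let $z\in B_r(x)$ and $r<\rho\le1$, so that
$B_\rho(z)\subset B_{3\rho}(y)$. If $\rho\le1/3$, then $\omega_u(z,\rho)\le9t$ by
\eqref{eq:incl}. If $\rho>1/3$, then $\omega_u(z,\rho)\le18\le9t$. Since $N>9$, we
conclude that $|E_{Nt}\cap B_r(x)|<\theta|B_r|$. This proves \eqref{eq:impl}.

\textbf{Step 2.} By Theorem \ref{thm:CC}(iii) there is $t_0\ge2$, depending only on
$p,\alpha,q,m$, such that $|E_{t_0}|<\theta|B_{1/5}|$. Let $t\ge t_0$. Since
$E_{Nt}$ is open and $\theta<1$, each $x\in E_{Nt}$ has a largest radius $r_x$ with
$|E_{Nt}\cap B_{r_x}(x)|\ge\theta|B_{r_x}|$, and $r_x<1/5$.

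Choose disjoint balls $B^j=B_{r_{x_j}}(x_j)$ such that the balls $5B^j$ cover
$E_{Nt}$. We use the maximality of the radii, the inequality
$|B^j|\le8|B^j\cap B_1|$, and \eqref{eq:impl}:
\[
|E_{Nt}|\le\sum_j\theta|5B^j|\le1000\,\theta\sum_j|B^j\cap B_1|
\le1000\,\theta\big(|E_t|+|F_{\delta t}|\big).
\]
By \eqref{eq:M}, the numbers $a_i:=N^{iq}|E_{N^it_0}|$ satisfy
\[
a_{i+1}\le\tfrac12a_i+CN^{i(q-m)}.
\]
Since $q<m$, we get $\sum_ia_i\le C$. This is the required bound for
$\|\Theta_1u\|_{L^q(B_1)}$.
\end{proof}

\appendix

\section{The limit equation in Lemma \ref{lem:density}}\label{app}

We keep the notation of \eqref{eq:conv}. Let $P$ be a polynomial of degree at most
two such that $h-P$ has a strict local maximum at $x_0$, with $h(x_0)=P(x_0)$.
Assume that $\xi:=sDP(x_0)+e\ne0$. We show that
\[
\gamma:=\tr(A(\xi)D^2P)\ge0 .
\]
The reverse inequality at local minima follows by changing signs. If $s>0$, these
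two facts mean that $h+(e/s)\cdot x$ is $p$-harmonic, by \cite{JLM}. If $s=0$, then
$\xi=e$ is a unit vector, and $h$ is a viscosity solution, hence a classical
solution, of $\tr(A(e)D^2h)=0$.

Suppose that $\gamma<0$. For $\sigma>0$ let $v_k:=w_k-P+\sigma$. By Lemma
\ref{lem:freeze},
\[
\M^+(D^2v_k)\ge-g_k,\qquad
g_k:=|f_k|+\big(\gamma+C_1|s_k(Dv_k+DP+\ell_k)-\xi|\big)^+,
\]
where $C_1$ does not depend on $k$ or $\sigma$. Choose $r>0$ so small that
$B_r(x_0)\subset\subset B_4$, that $h<P$ in $\overline{B_r(x_0)}\setminus\{x_0\}$,
and that
\[
C_1|sDP(x)+e-\xi|\le|\gamma|/3\qquad\text{in }B_r(x_0).
\]
Then choose $\sigma$ so small that $h-P+\sigma<0$ on $\partial B_r(x_0)$ and
$2C_1\sigma/r\le|\gamma|/3$.

For large $k$ we have $v_k<0$ on $\partial B_r(x_0)$ and
$\sigma/2\le\max v_k\le2\sigma$. Let $x$ belong to the contact set $\mathcal C$ of
Theorem \ref{thm:CC}(i). The tangent plane of $v_k$ at $x$ is nonnegative in
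$B_r(x)$ and is at most $2\sigma$ at $x$. Hence $|Dv_k(x)|\le2\sigma/r$. Since
$s_k\le1$, $s_k\to s$ and $s_k\ell_k\to e$, it follows that $g_k=|f_k|$ on
$\mathcal C$ for large $k$. Theorem \ref{thm:CC}(i) gives
\[
\sigma/2\le Cr\|f_k\|_{L^3(B_4)}\to0,
\]
which is impossible.

\end{document}
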